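\documentclass{article}
\usepackage{amssymb, amsmath, amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\Real}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\V}{\mathcal V}
\newcommand{\PP}{\mathbb P}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{The Initial Data of Weak Solutions of the Navier--Stokes and Euler Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine all initial data for which the incompressible
Navier--Stokes equations have a weak solution, in any dimension
$d\geq2$ and with periodic or no-slip boundary conditions. They are
the solenoidal parts of divergences of integrable symmetric tensors.
Every such datum, whatever its size, has infinitely many global weak
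solutions which are smooth for all positive times. This covers all
data in $L^1$ and in $H^{-1}$, whereas some arbitrarily small data
in $B^{-1}_{\infty,r}$, $r>2$, have no weak solution. The periodic
Euler equations are solvable for exactly the same data, and for them
we also find the possible growth rates of the energy as $t\to0$.
\end{abstract}

\section{Introduction}
Throughout, $d\geq2$, and $\Omega$ is either the torus
$\T^d=\Real^d/(2\pi\mathbb Z)^d$ or a bounded domain in $\Real^d$
with smooth boundary. Let $\V$ be the space of divergence-free fields
$\phi\in C^\infty(\overline\Omega;\Real^d)$ which have mean zero in
the first case and vanish on $\partial\Omega$ in the second. We write
$L^p_\sigma$ for the closure of $\V$ in $L^p$, $\norm{\cdot}_p$ for
the norm of $L^p(\Omega)$, and $D\phi$ for the symmetric part of
$\nabla\phi$. By an \emph{initial datum} we mean any linear
functional on $\V$; vector fields act on $\V$ by integration. An
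integrable field $S$ of symmetric matrices defines the datum
$\langle\PP\dv S,\phi\rangle=-\int_\Omega S:D\phi\,dx$, and we set
\begin{equation}
\begin{aligned}
X&=\{\PP\dv S:\ S\in L^1(\Omega;\Real^{d\times d}),\ S=S^T\},\\
\norm{f}_X&=\inf\{\norm{S}_1:\ S=S^T,\ \PP\dv S=f\}.
\end{aligned}
\end{equation}

We consider the equations
\begin{equation}\label{ns}
\begin{aligned}
\partial_tv+\dv(v\otimes v)+\nabla p&=\nu\Delta v\\
\dv v&=0
\end{aligned}
\end{equation}
with $\nu>0$ and with $v=0$ on $\partial\Omega$. On the torus we also
allow $\nu=0$. For $0<T\leq\infty$, a \emph{weak solution} on $[0,T)$
with datum $v_0$ is a field $v\in L^2_{loc}([0,T);L^2_\sigma)$ such
that
\begin{equation}\label{weak}
\int_0^T\!\!\int_\Omega\bigl(v\cdot(\partial_t\phi+\nu\Delta\phi)
+v\otimes v:D\phi\bigr)\,dx\,dt+\langle v_0,\phi(0)\rangle=0
\end{equation}
for all $\phi\in C_c^\infty(\overline\Omega\times[0,T);\Real^d)$ with
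$\phi(t)\in\V$ for every $t$ (cf.\ \cite{fjr}). Thus we ask only that
$v\otimes v$ be integrable up to the initial time.

For which $v_0$ does a weak solution exist? If $\nu>0$, it does for
$v_0\in L^2_\sigma$, by the theorems of J.~Leray \cite{leray} and
E.~Hopf \cite{hopf}. Rougher data have been treated under a smallness
condition in critical spaces, up to $BMO^{-1}$ \cite{kt}, and after
randomisation in Sobolev spaces of negative order \cite{nps}. The
closest earlier result is due to A.~Cheskidov and H.~Hou \cite{ch}.
For all data in the closure of the smooth fields in certain Besov and
Triebel--Lizorkin spaces of negative order, they construct global
solutions which are smooth for $t>0$ and continuous at $t=0$. If
$\nu=0$, E.~Wiedemann \cite{wiedemann} proved existence for all
$v_0\in L^2_\sigma$, and the circular vortex filament, which has
infinite energy, was treated in \cite{ghm}.

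These results give sufficient conditions. We give a condition which
is also necessary, as Widder's theorem \cite{widder} does for
positive solutions of the heat equation. It involves neither the
viscosity nor the size of the datum.

\begin{thm}\label{main}
Let $\nu>0$, or let $\nu=0$ and $\Omega=\T^d$. For an initial datum
$v_0$ the following are equivalent.
\begin{enumerate}
\item[(i)] There is a weak solution with datum $v_0$ on some interval
$[0,T)$.
\item[(ii)] $v_0\in X$.
\item[(iii)] There are infinitely many weak solutions with datum
$v_0$ on $[0,\infty)$ for which $\norm{v(t)}_2$ agrees a.e.\ with a
finite non-increasing function on $(0,\infty)$.
\end{enumerate}
If $\nu>0$, the solutions in (iii) can be chosen in
$C^\infty(\overline\Omega\times(0,\infty))$.
\end{thm}

In the usual scales of function spaces, the threshold for existence
lies at the order $-1$.

\begin{cor}\label{scales}
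(a) The statements of Theorem \ref{main} hold for every
$v_0\in W^{-1,p}$, $1<p<\infty$. In particular they hold for every
datum in $H^{-1}$ or $L^1$ and for every finite measure.

(b) On $\T^d$ there is a divergence-free $v_0$, belonging to
$B^{-1}_{\infty,r}$ for all $r>2$ and hence to $W^{s,p}$ for all
$s<-1$ and all $p$, such that no nonzero multiple of $v_0$ has a weak
solution, for any $\nu\geq0$ and on any time interval.
\end{cor}

Since $B^{-1}_{\infty,2}\subset H^{-1}$, the range of $r$ in (b) is
optimal. The datum in (b) is a shear flow. For $\nu>0$ its heat flow
solves (\ref{ns}) classically at positive times and converges to
$v_0$ in $B^{-1}_{\infty,r}$. So attaining a datum in a norm of
negative order does not imply that the datum has a weak solution.

The existence part of Theorem \ref{main} follows from two more
precise results. The first says that a viscous solution with a given
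datum can be made to follow any decaying mild solution (see Section
\ref{prelim}) after an arbitrarily short time.

\begin{thm}\label{viscous}
Let $\nu>0$, and let $U\in C([0,\infty);L^{2d}_\sigma)$ be a mild
solution of (\ref{ns}) with $\norm{U(t)}_{2d}\to0$ as $t\to\infty$,
for instance $U=0$. For every $v_0\in X$ and $\eps>0$ there is a weak
solution $v\in C^\infty(\overline\Omega\times(0,\infty))$ with datum
$v_0$ such that
\begin{equation}
\begin{aligned}
\norm{v-U}_{L^2(\Omega\times(0,\infty))}&\leq
C_d\norm{v_0-U(0)}_X^{1/2}+\eps,\\
\sup_{t\geq\eps}\norm{v(t)-U(t)}_{2d}&\leq\eps,
\end{aligned}
\end{equation}
where $C_d$ depends only on $d$.
\end{thm}

The second determines, up to a constant factor, how much energy an
inviscid solution needs near $t=0$.

\begin{thm}\label{inviscid}
Let $\nu=0$ and $\Omega=\T^d$, and let $h:(0,1]\to(0,\infty)$ be
continuous, non-increasing and integrable. For $v_0\in X$ the
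following are equivalent.
\begin{enumerate}
\item[(a)] There are a constant $C$ and a weak solution on $[0,1)$
with datum $v_0$ such that $\norm{v(t)}_2^2\leq Ch(t)$ for a.e.\ $t$.
\item[(b)] There is a constant $C$ such that for every $t\in(0,1]$
some $a\in L^2_\sigma$ satisfies $\norm{a}_2^2\leq Ch(t)$ and
$\norm{v_0-a}_X\leq C\int_0^th(s)\,ds$.
\end{enumerate}
In this case, for every sufficiently large $M$ there are infinitely
many weak solutions on $[0,\infty)$ with datum $v_0$ and
$\norm{v(t)}_2^2=Mh(\min\{t,1\})$ for a.e.\ $t$. Every $v_0\in X$
satisfies (b) for some such $h$.
\end{thm}

The case $h=1$ corresponds to the $L^2$ data of \cite{wiedemann}. For
data in weak $L^2$ one can take $h(t)=\log(e/t)$. This includes the
velocity of any smooth closed vortex filament in $\T^3$, and every
velocity on $\T^2$ whose vorticity is a finite measure.

To prove Theorem \ref{viscous} we start from a datum with a global
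smooth solution and add to it a field
$\PP\dv(\alpha^2\xi\otimes\xi)$ together with a shear wave of
frequency and amplitude $N$. The wave dies out in a time of order
$N^{-2}$, and during this time its Reynolds stress removes the added
field. The new solution is therefore global as well, and the square
of its distance from the old one in $L^2_{x,t}$ is about
$\int\alpha^2$. This cost is linear in the stress, which is why we
reach all of $X$. The transfer from high to low frequencies is that
of J.~Bourgain and N.~Pavlovi\'c \cite{bp}. Infinite cascades of such
transfers were introduced in \cite{cp} and developed in
\cite{cdp,mny,ch}. We use concentrated profiles as in \cite{bv}, and
we add one rank-one tensor at a time as in \cite{nash}. Our waves
have compact support, so the boundary causes no difficulty. Theorem
\ref{inviscid} rests on the subsolution criterion of C.~De Lellis and
L.~Sz\'ekelyhidi Jr.\ \cite{dls}.

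The waves just described have large energy. Even when $v_0$ is
smooth, we obtain no bound on $\norm{v(t)}_2$ as $t\to0$ in Theorem
\ref{viscous}, and no energy inequality starting from $t=0$. Our
results therefore say nothing about the regularity or uniqueness of
Leray--Hopf solutions. We do not know a viscous analogue of Theorem
\ref{inviscid}.

\section{Preliminaries}\label{prelim}
The space $X$ is a quotient of $L^1$ by a closed subspace, hence a
Banach space. For $1<p<\infty$, Korn's inequality
$\norm{\nabla\phi}_{p'}\leq C\norm{D\phi}_{p'}$ on $\V$ and the
Hahn--Banach theorem show that every datum $f$ which is bounded with
respect to $\norm{\nabla\phi}_{p'}$ has the form $\PP\dv S$ with
$S\in L^p$, and that
\begin{equation}\label{embed}
\norm{f}_X\leq C\sup\{\langle f,\phi\rangle:\ \phi\in\V,\
\norm{\nabla\phi}_{p'}\leq1\}.
\end{equation}
In particular $L^2_\sigma\subset X$ continuously. For
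$S\in C_c^\infty(\Omega)$, the datum $\PP\dv S$ is the image of the
field $\dv S$ under the Helmholtz projection onto $L^p_\sigma$, which
we also denote by $\PP$. Hence $L^2_\sigma$ is dense in $X$.

Next we recall the theory of mild solutions. Let $\nu=1$ and $q=2d$,
and let $A=-\PP\Delta$ be the Stokes operator. It generates a strongly
continuous semigroup $e^{-tA}$ on $L^q_\sigma$, and for some $c>0$
\begin{equation}\label{stokes}
\begin{aligned}
\norm{e^{-tA}\PP f}_q&\leq Ce^{-ct}\norm{f}_q,\\
\norm{e^{-tA}\PP\dv F}_q&\leq Ce^{-ct}
\min\{t^{-1/2}\norm{F}_q,\ t^{-3/4}\norm{F}_{q/2}\}.
\end{aligned}
\end{equation}
A \emph{mild solution} with datum $a\in L^q_\sigma$ is a solution
$u\in C([0,T);L^q_\sigma)$ of
\begin{equation}\label{mild}
u(t)=e^{-tA}a-\int_0^te^{-(t-s)A}\PP\dv(u\otimes u)(s)\,ds.
\end{equation}
It is a weak solution, and it is smooth in
$\overline\Omega\times(0,T)$. For these facts see \cite{gm}; on the
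torus $e^{-tA}$ is the heat semigroup. By (\ref{stokes}) and the
contraction principle, each $a\in L^q_\sigma$ has a unique maximal
mild solution $u[a]$. It continues as long as its $L^q$ norm stays
bounded, and on compact subintervals of its lifespan it depends
continuously on $a$. If $\norm{a}_q$ is small, then $u[a]$ is global
and $\norm{u[a](t)}_q\leq Ce^{-ct/2}\norm{a}_q$. Consequently
\begin{equation}
G=\{a\in L^q_\sigma:\ u[a]\text{ is global and }
\norm{u[a](t)}_q\to0\text{ as }t\to\infty\}
\end{equation}
is an open neighbourhood of $0$ in $L^q_\sigma$, and the map
\begin{equation}\label{cont}
G\ni a\mapsto u[a]\in L^\infty(0,\infty;L^q)\cap L^2(0,\infty;L^q)
\end{equation}
is continuous. Indeed, one uses continuous dependence up to a time at
which $u[a]$ is small, and the decay estimate afterwards.

Finally, we need the following result from \cite[Section 3]{dls}. As
in \cite{wiedemann}, we use its periodic version.

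\begin{thm}\label{convex}
Let $I$ be a compact interval, and let $(\bar v,\bar u,\bar q)$ be
smooth on $\T^d\times I$, with $\bar v(t)\in\V$, $\bar u$ symmetric
and trace-free, and
\begin{equation}\label{linear}
\partial_t\bar v+\dv\bar u+\nabla\bar q=0.
\end{equation}
Suppose that $\bar e\in C(\T^d\times I)$ satisfies
$\frac d2\lambda_{max}(\bar v\otimes\bar v-\bar u)<\bar e$
everywhere. Then the Euler equations have infinitely many weakly
continuous weak solutions $v:I\to L^2_\sigma$ which equal $\bar v$ at
both endpoints of $I$ and satisfy $\frac12|v(x,t)|^2=\bar e(x,t)$ for
a.e.\ $x$ and every interior time $t$.
\end{thm}

\section{Proof of Theorem \ref{viscous}}
The substitution $v(x,t)=\nu u(x,\nu t)$ multiplies both the squared
$L^2_{x,t}$ norm and the $X$ norm by $\nu$, so we may assume $\nu=1$.
In this section $\norm{\cdot}$ is the norm of
$L^2(\Omega\times(0,\infty))$.

\begin{lem}\label{wave}
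Let $a\in G$, $\alpha\in C_c^\infty(\Omega)$ and $\eps>0$, and let
$\xi$ be a unit vector parallel to an element of $\mathbb Z^d$. Then
there is $b\in G$ with
\begin{align}
\norm{b-a-\PP\dv(\alpha^2\xi\otimes\xi)}_X&\leq\eps,\label{w1}\\
\norm{u[b]-u[a]}&\leq\norm{\alpha}_2+\eps,\label{w2}\\
\sup_{t\geq\eps}\norm{u[b](t)-u[a](t)}_q&\leq\eps.\label{w3}
\end{align}
\end{lem}

\begin{proof}
\emph{Step 1: The wave.} We denote the mean of a $2\pi$-periodic
function of $\theta$ by $\langle\cdot\rangle$. By concentrating a
bump function of integral zero, we find a smooth $2\pi$-periodic
$W_0$ with
\[
\langle W_0\rangle=0,\qquad\langle W_0^2\rangle=2,\qquad
\sqrt2\,\norm{\alpha}_1\langle|W_0|\rangle<\eps.
\]
Let $W(\sigma,\theta)$ be the periodic solution of
$W_\sigma=W_{\theta\theta}$ with $W(0,\cdot)=W_0$. Then $W$ and its
derivatives are $O(e^{-\sigma})$, and
$g(\sigma)=\langle W_\theta^2\rangle$ satisfies
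\begin{equation}\label{gone}
\int_0^\infty g(\sigma)\,d\sigma=\tfrac12\langle W_0^2\rangle=1.
\end{equation}
Moreover $W_\theta^2=g+Z_\theta$, where $Z$ is periodic in $\theta$
and $Z=O(e^{-\sigma})$.

Choose $k\in\mathbb Z^d\setminus\{0\}$ orthogonal to $\xi$, put
$n=k/|k|$, and let $N\to\infty$ through integer multiples of $|k|$.
Constants below do not depend on $N$, and $W$, $Z$, $g$ are evaluated
at $(\sigma,\theta)=(N^2t,Nn\cdot x)$. Set
\begin{equation}\label{defw}
\begin{aligned}
w&=\dv\bigl(\alpha W(\xi\otimes n-n\otimes\xi)\bigr)\\
&=N\alpha W_\theta\,\xi
+W\bigl((\partial_n\alpha)\xi-(\partial_\xi\alpha)n\bigr),
\end{aligned}
\end{equation}
where $(\dv F)_i=\sum_j\partial_jF_{ij}$. Then $w(t)\in\V$ and
$|w|\leq C\kappa$, where $\kappa(t)=Ne^{-N^2t}$. We take
\[
b=a+\PP z+w(0),\qquad z=\dv(\alpha^2\xi\otimes\xi).
\]
To check (\ref{w1}), write
\[
w(0)=\dv\bigl(\alpha W_0(\xi\otimes n+n\otimes\xi)\bigr)
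-2W_0(\partial_\xi\alpha)n.
\]
The tensor here is symmetric, and its $L^1$ norm tends to
$\sqrt2\norm{\alpha}_1\langle|W_0|\rangle<\eps$. The last term tends
to zero weakly in $L^2$, hence in $X$ by (\ref{embed}) and Rellich's
theorem. So (\ref{w1}) holds for large $N$.

\emph{Step 2: The equation of the wave.} We claim that
\begin{equation}\label{resid}
(\partial_t-\Delta)w+\dv(w\otimes w)=N^2g\,z+\dv F+f,
\qquad|F|+|f|\leq C\kappa,
\end{equation}
with $F$ and $f$ smooth and supported in the support of $\alpha$.
First,
\[
(\partial_t-\Delta)(\alpha W)
=-2N(\partial_n\alpha)W_\theta-(\Delta\alpha)W=O(\kappa),
\]
so $(\partial_t-\Delta)w$ is the divergence of a tensor of size
$O(\kappa)$. Next, (\ref{defw}) gives
$w\otimes w=N^2W_\theta^2\alpha^2\xi\otimes\xi+O(\kappa)$. Since
$\xi\cdot n=0$,
\[
\dv(N^2W_\theta^2\alpha^2\xi\otimes\xi)=N^2W_\theta^2z
=N^2g\,z+\dv(NZ\,z\otimes n)-NZ\,\partial_nz,
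\]
and $NZ=O(\kappa)$. This proves (\ref{resid}).

\emph{Step 3: A bound independent of $N$.} Let $U=u[a]$ and
$y=u[b]-w$. On the lifespan of $u[b]$, (\ref{mild}) and (\ref{resid})
give
\[
y(t)=e^{-tA}a+r(t)-\int_0^te^{-(t-s)A}\PP\bigl(f+\dv(F+w\otimes y
+y\otimes w+y\otimes y)\bigr)\,ds,
\]
where
\[
r(t)=e^{-tA}\PP z-\int_0^{N^2t}g(\sigma)\,
e^{-(t-\sigma/N^2)A}\PP z\,d\sigma.
\]
We have $\norm{r(t)}_q\leq C$. By (\ref{gone}) and dominated
convergence, $\norm{r(t)}_q\to0$ as $N\to\infty$ for each $t>0$.

Put $m(t)=\norm{y(t)-U(t)}_q$. We subtract the equation (\ref{mild})
for $U$, and use (\ref{stokes}) and the boundedness of $U$ in $L^q$.
For $t\leq1$ in the lifespan of $u[b]$ this yields
\begin{equation}\label{volterra}
m(t)\leq\norm{r(t)}_q
+C_1\int_0^t\frac{\kappa(s)(1+m(s))}{(t-s)^{1/2}}\,ds+Q(t),
\end{equation}
where
\[
Q(t)=C_1\int_0^t\frac{m(s)+m(s)^2}{(t-s)^{3/4}}\,ds.
\]
By H\"older's inequality, the integral in (\ref{volterra}) is at most
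\[
\Bigl(\int_0^t(t-s)^{-3/4}\kappa(s)^{1/2}\,ds\Bigr)^{2/3}
\Bigl(\int_0^t\kappa^2(1+m)^3\,ds\Bigr)^{1/3}.
\]
The first of these two integrals equals
$\int_0^{N^2t}(N^2t-\sigma)^{-3/4}e^{-\sigma/2}\,d\sigma$, which is
bounded uniformly in $N$ and $t$. Hence, as long as $Q\leq1$,
\[
(1+m(t))^3\leq C+C\int_0^t\kappa^2(1+m)^3\,ds.
\]
Since $\int_0^\infty\kappa^2\,ds=\frac12$, Gronwall's lemma then gives
$m\leq K$ with a constant $K\geq1$. Fix $t_0\in(0,1]$ such that
\begin{equation}\label{tzero}
4C_1t_0^{1/4}(K+K^2)\leq\tfrac12.
\end{equation}
If $t\leq t_0$ and $Q\leq1$ on $[0,t]$, it follows that
$Q\leq\frac12$ on $[0,t]$. As $Q$ is continuous and $Q(0)=0$, the
bound $m\leq K$ persists. Thus $u[b]$ exists beyond $t_0$, and
$m\leq K$ on $[0,t_0]$.

\emph{Step 4: The limit $N\to\infty$.} Let
$\bar m(t)=\limsup_{N\to\infty}m(t)$ for $0<t\leq t_0$. Because
\[
\int_0^t(t-s)^{-1/2}\kappa(s)\,ds\leq C(1+N^2t)^{-1/2},
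\]
the first two terms on the right of (\ref{volterra}) tend to zero.
Fatou's lemma, applied to $K-m$, and (\ref{tzero}) give
\[
\bar m(t)\leq C_1(1+K)\int_0^t\frac{\bar m(s)}{(t-s)^{3/4}}\,ds
\leq\tfrac12\sup_{(0,t_0]}\bar m.
\]
Hence $\bar m=0$. For $\tau=\min\{\eps,t_0\}$ we also have
$w(\tau)\to0$ uniformly, so $u[b](\tau)\to U(\tau)$ in $L^q$. Since
$U(\tau)\in G$ and $G$ is open, $b\in G$ for large $N$. By
(\ref{cont}), $u[b]\to U$ in
$L^\infty(\tau,\infty;L^q)\cap L^2(\tau,\infty;L^q)$. This gives
(\ref{w3}).

On $(0,\tau)$ we have $u[b]-U=w+(y-U)$, and $y-U\to0$ in
$L^2(0,\tau;L^q)$ by dominated convergence. Finally, (\ref{defw}) and
(\ref{gone}) imply
\[
\norm{w}^2=\int_0^\infty\!\!\int_\Omega\alpha(x)^2
W_\theta(\sigma,Nn\cdot x)^2\,dx\,d\sigma+O(N^{-1})
\to\norm{\alpha}_2^2.
\]
Therefore (\ref{w2}) holds for large $N$.
\end{proof}

\begin{lem}\label{stage}
Let $a\in G$, $v_0\in X$ and $\eps>0$. Then there is $b\in G$ which
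satisfies (\ref{w3}) and
\[
\norm{b-v_0}_X\leq\eps,\qquad
\norm{u[b]-u[a]}\leq C_d\norm{v_0-a}_X^{1/2}+\eps.
\]
\end{lem}

\begin{proof}
Let $\eta>0$, and write $v_0-a=\PP\dv S$ with
$\norm{S}_1\leq\norm{v_0-a}_X+\eta$. Put $\rho=\sum_{i,j}|S_{ij}|$,
and let $e_1,\dots,e_d$ be the standard basis. Then
\[
S+\rho I=\sum_{i<j}\sum_\pm(S_{ij})_\pm(e_i\pm e_j)\otimes(e_i\pm e_j)
+\sum_i\Bigl(S_{ii}+\rho-\sum_{j\neq i}|S_{ij}|\Bigr)e_i\otimes e_i,
\]
where $s_\pm=\max\{\pm s,0\}$. Thus
$S+\rho I=\sum_{l=1}^{d^2}c_l\,\xi_l\otimes\xi_l$, with unit vectors
$\xi_l$ as in Lemma \ref{wave} and integrable $c_l\geq0$. Taking
traces gives $\sum_lc_l\leq d(d+1)|S|$. Also $\PP\dv(\rho I)=0$.
Approximating $\sqrt{c_l}$ in $L^2$, we obtain
$\alpha_l\in C_c^\infty(\Omega)$ with
\[
\Bigl\Vert v_0-a-\sum_l\PP\dv(\alpha_l^2\xi_l\otimes\xi_l)\Bigr\Vert_X
\leq\eta,\qquad
\sum_l\norm{\alpha_l}_2\leq C_d\norm{S}_1^{1/2}+\eta.
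\]
Now apply Lemma \ref{wave} with tolerance $\eta$ for
$l=1,\dots,d^2$ in turn, each time to the element of $G$ produced by
the previous application. If $\eta$ is small enough, the last element
has the required properties.
\end{proof}

We can now prove the theorem. Let $\eta>0$, $\eps_j=4^{-j}\eta$ and
$a_0=U(0)\in G$. For $j\geq1$, let $a_j\in G$ be given by Lemma
\ref{stage}, applied to $a_{j-1}$, $v_0$ and $\eps_j$. Then
$a_j\to v_0$ in $X$, and
\[
\sum_{j\geq1}\norm{u[a_j]-u[a_{j-1}]}
\leq C_d\norm{v_0-a_0}_X^{1/2}+C_d\sqrt\eta+\eta.
\]
So $u[a_j]$ converges in $L^2(\Omega\times(0,\infty))$ to some $v$.
Every term of (\ref{weak}) passes to the limit, and $v$ is a weak
solution with datum $v_0$.

By (\ref{w3}), the convergence is also uniform in $L^q$ on
$[\tau,\infty)$ for each $\tau>0$. Hence $v(\tau+\cdot)$ is a mild
solution for each $\tau>0$, and $v$ is smooth in
$\overline\Omega\times(0,\infty)$. Moreover
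$\norm{v(t)-U(t)}_q\leq\eta$ for $t\geq\eta$. It remains to choose
$\eta$ with $C_d\sqrt\eta+\eta\leq\eps$. \qed

\section{Proof of Theorem \ref{inviscid}}
Suppose that (a) holds. For a.e.\ $t$, (\ref{weak}) gives
\[
v_0=v(t)+\PP\dv\int_0^tv\otimes v\,ds.
\]
So $a=v(t)$ satisfies the bounds in (b) for a.e.\ $t$. Since $h$ is
continuous and positive, (b) follows for every $t$ with a larger
constant.

Suppose now that (b) holds. As in \cite{wiedemann}, we construct a
solution of (\ref{linear}) by prescribing $\bar v$ and inverting the
divergence. We first note that, for $f\in\V$ and $\eta>0$, there is a
smooth symmetric trace-free $S$ with $\PP\dv S=f$ and
$\norm{S}_1\leq\norm{f}_X+\eta$. Indeed, take an almost optimal
$S'\in L^1$, let $S'_\ell$ and $f_\ell$ be mollifications at a small
scale $\ell$, and let $S$ be the trace-free part of
$S'_\ell+2D\Delta^{-1}(f-f_\ell)$.

Put $H(t)=\int_0^th(s)\,ds$, and define $t_j$ for $j\geq0$ by
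$H(t_j)=2^{-j}H(1)$. By (b) and the density of $\V$ in $L^2_\sigma$,
there are $a_j\in\V$ with
\[
\norm{a_j}_2^2\leq Ch(t_j),\qquad\norm{v_0-a_j}_X\leq C2^{-j}.
\]
Let $a_{-1}=0$, and choose smooth symmetric trace-free $S_j$ with
\[
\PP\dv S_j=a_j-a_{j-1},\qquad\norm{S_j}_1\leq C2^{-j}.
\]
The integral of $h$ over $I_j=[t_{j+1},t_j]$ is $2^{-j-1}H(1)$. So
there is a smooth function $\theta_j$ which increases from $0$ to $1$
on $I_j$ and satisfies $\theta_j'\leq C2^jh$. On $I_j$ we set
\[
\bar v=a_j+\theta_j(t)(a_{j-1}-a_j),\qquad\bar u=\theta_j'(t)S_j.
\]
These fields solve (\ref{linear}) with a smooth $\bar q$. On the
intervals $[j,j+1]$, $j\geq1$, we let $\bar v$, $\bar u$, $\bar q$
vanish and put $h=h(1)$.

The function $e_0=\frac d2(|\bar v|^2+|\bar u|)$ dominates
$\frac d2\lambda_{max}(\bar v\otimes\bar v-\bar u)$. Since $h$ is
non-increasing, $\int e_0\,dx\leq C_2h(t)$ with one constant $C_2$ for
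all the intervals. For $M>2C_2$ we may therefore apply Theorem
\ref{convex} on each interval, with
\[
\bar e=e_0+(2\pi)^{-d}\Bigl(\frac M2h(t)-\int_{\T^d}e_0\,dx\Bigr).
\]
The solutions obtained agree at the common endpoints. Together they
form a field $v$ with $\norm{v(t)}_2^2=Mh(t)$ for a.e.\ $t>0$, which
is a weak solution on $[t_{j+1},\infty)$ with datum $a_j$ for every
$j\geq0$. As $h$ is integrable near $0$ and $a_j\to v_0$ in $X$, we
obtain (\ref{weak}) by letting $j\to\infty$. There are infinitely many
choices of $v$ already on $I_0$. This proves (a) and the statement
which follows the equivalence.

Finally, let $v_0\in X$ be arbitrary. Since $L^2_\sigma$ is dense in
$X$, the function
\[
E(s)=\inf\{\norm{a}_2^2:\ a\in L^2_\sigma,\ \norm{v_0-a}_X\leq s\}
\]
is finite and non-increasing on $(0,\infty)$. Choose a continuous
non-increasing $\omega\geq E+1$, and define $H$ by
$\int_0^{H(t)}\omega(s)^{-1}ds=t$. Then $h=H'=\omega(H)$ is
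continuous, positive, non-increasing and integrable on $(0,1]$. Since
$E(H(t))<h(t)$, condition (b) holds. \qed

\medskip
To verify the example given after Theorem \ref{inviscid}, let $v_0$ be
a divergence-free field of mean zero in weak $L^2$, and let $a$ be its
mollification at scale $t$. Then $a$ is bounded in weak $L^2$ and
$|a|\leq Ct^{-d}$, so $\norm{a}_2^2\leq C\log(e/t)$. By (\ref{embed}),
$\norm{v_0-a}_X\leq Ct\norm{v_0}_{3/2}$. Thus (b) holds with
$h(t)=\log(e/t)$.

\section{Proofs of Theorem \ref{main} and Corollary \ref{scales}}
To show that (i) implies (ii), we must control the viscous term in
(\ref{weak}) using only the symmetric gradient of $\phi(0)$. We do
this with a suitable extension of $\phi(0)$ to positive times. Let $V$
be the closure of $\V$ in $H^1$, and recall that
$\norm{\nabla\phi}_2^2=2\norm{D\phi}_2^2$ on $V$.

\begin{lem}\label{extension}
There are $t_*>0$ and $C$, depending only on $\Omega$, with the
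following property. If $\phi\in V$ and $L=\norm{D\phi}_\infty<\infty$,
then there is $\Phi\in C^\infty(\overline\Omega\times(0,t_*])$ with
$\Phi(t)\in\V$ and
\begin{gather*}
\norm{D\Phi(t)}_\infty\leq CL,\qquad
\norm{\Phi(t)-\phi}_2\leq CL\sqrt t,\\
\int_0^{t_*}\bigl(\norm{\partial_t\Phi}_2^2
+\norm{\Delta\Phi}_2^2\bigr)\,dt\leq CL^2.
\end{gather*}
\end{lem}

\begin{proof}
If $\Omega$ is a bounded domain, extend $\phi$ by zero. Let
$\ell=\sqrt t$, and let $\phi_\ell$ be the convolution of $\phi$ with
a standard radial mollifier supported in the ball of radius $\ell$.
Then $\phi_\ell$ satisfies the first two bounds. The Fourier multiplier
of the mollification has the form $\mu(t|k|^2)$, with $\mu$ smooth and
rapidly decreasing on $[0,\infty)$. By Plancherel's theorem,
\[
\int_0^\infty\bigl(\norm{\partial_t\phi_\ell}_2^2
+\norm{\Delta\phi_\ell}_2^2\bigr)\,dt
\leq\norm{\nabla\phi}_2^2\int_0^\infty(\mu'^2+\mu^2)\,ds\leq CL^2.
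\]
On the torus we can thus take $\Phi=\phi_\ell$.

In a bounded domain we have to restore the boundary condition. Let
$\delta(x)=\operatorname{dist}(x,\partial\Omega)$. Integrating
$D\phi_\ell$ along segments and letting $\ell\to0$, we get
\[
|(\phi(x)-\phi(y))\cdot(x-y)|\leq L|x-y|^2
\]
at all Lebesgue points $x,y$ of $\phi$. For $x\in\Omega$ near the
boundary, let $y$ range over the exterior ball of radius $\delta(x)$
which touches $\partial\Omega$ at the point nearest to $x$. Then
$\phi(y)=0$ and $|x-y|\leq3\delta(x)$. Comparing opposite points of
the ball, we find
\begin{equation}\label{hardy}
|\phi(x)|\leq9L\delta(x).
\end{equation}

Choose $\chi\in C^\infty(\Real;[0,2])$ with $\chi(0)=2$ and $\chi=0$
on $[1,\infty)$. For small $\ell$ and $x\in\overline\Omega$ put
\[
\Theta(x)=x-\ell\,\chi(\delta(x)/\ell)\,\nabla\delta(x),\qquad
\Phi=\operatorname{adj}(\nabla\Theta)\,(\phi_\ell\circ\Theta),
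\]
where $\operatorname{adj}$ denotes the adjugate matrix. Piola's
identity gives
$\dv\Phi=\det(\nabla\Theta)\,(\dv\phi_\ell)\circ\Theta=0$. For
$x\in\partial\Omega$, the point $\Theta(x)$ has distance $2\ell$ from
$\Omega$, so $\Phi(x)=0$. Thus $\Phi(t)\in\V$.

The difference $\psi=\Phi-\phi_\ell$ vanishes outside the layer
$\{\delta<\ell\}$, which has measure at most $C\ell$. If $x$ lies in
this layer, then $x$ and $\Theta(x)$ are within $2\ell$ of
$\partial\Omega$. At such points (\ref{hardy}) gives
$|\nabla^i\phi_\ell|\leq CL\ell^{1-i}$ for $i=0,1,2$ and
$|\partial_\ell\phi_\ell|\leq CL$. Also
$|\nabla^{i+1}\Theta|+|\partial_\ell\nabla^i\Theta|\leq C\ell^{-i}$
for $i=0,1,2$. Hence
\[
\ell^{-1}|\psi|+|\nabla\psi|+\ell|\nabla^2\psi|
+\ell|\partial_t\psi|\leq CL.
\]
In particular
$\norm{\partial_t\psi}_2^2+\norm{\Delta\psi}_2^2\leq CL^2t^{-1/2}$,
which is integrable. So $\Phi$ satisfies all three bounds.
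\end{proof}

As a first consequence, every $f\in X$ satisfies
\begin{equation}\label{dual}
\norm{f}_X\leq C\sup\{\langle f,\phi\rangle:\ \phi\in\V,\
\norm{D\phi}_\infty\leq1\}.
\end{equation}
To see this, write $f=\PP\dv S$. By the Hahn--Banach theorem,
$\norm{f}_X=-\int S:B\,dx$ for some symmetric $B$ with
$\norm{B}_\infty\leq1$ which annihilates the kernel of $\PP\dv$ in
$L^1$. This kernel contains all symmetric $L^2$ fields orthogonal to
$\{D\phi:\phi\in\V\}$. Hence $B=D\phi$ for some $\phi\in V$. With
$\Phi$ from Lemma \ref{extension}, $D\Phi(t)$ is bounded by $C$ and
converges to $B$ weakly* in $L^\infty$ as $t\to0$. So
$\langle f,\Phi(t)\rangle\to\norm{f}_X$, and (\ref{dual}) follows.

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $v$ is a weak solution with datum $v_0$. Since
$\norm{v(t)}_2^2$ is integrable near $0$, the map
$t\mapsto v(t)\in L^2$ has Lebesgue points $t_j\downarrow0$, all
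smaller than $T$ and $t_*$, with $t_j\norm{v(t_j)}_2^2\to0$. Let
$\phi\in\V$, and let $\Phi$ be given by Lemma \ref{extension}. Testing
(\ref{weak}) with $\Phi$ times cut-off functions of time, we obtain
for $i>j$
\[
\Bigl[\int_\Omega v\cdot\Phi\,dx\Bigr]_{t_i}^{t_j}
=\int_{t_i}^{t_j}\!\!\int_\Omega\bigl(v\cdot(\partial_t\Phi
+\nu\Delta\Phi)+v\otimes v:D\Phi\bigr)\,dx\,dt.
\]
Testing in the same way with $\phi$ shows that
$\int v(t_i)\cdot\phi\,dx\to\langle v_0,\phi\rangle$. Because
$\norm{v(t_i)}_2\norm{\Phi(t_i)-\phi}_2\to0$, the integrals
$\int v(t_i)\cdot\Phi(t_i)\,dx$ have the same limit. We let
$i\to\infty$ and use the bounds of Lemma \ref{extension}. With
$\gamma_j=\norm{v}_{L^2(\Omega\times(0,t_j))}$, this gives
\[
|\langle v_0-v(t_j),\phi\rangle|\leq
C\bigl(\sqrt{t_j}\,\norm{v(t_j)}_2+(1+\nu)\gamma_j+\gamma_j^2\bigr)
\norm{D\phi}_\infty.
\]
The bracket does not depend on $\phi$ and tends to zero. By
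(\ref{dual}), $v(t_j)$ is a Cauchy sequence in $X$, and its limit is
$v_0$. So (i) implies (ii).

Next let $v_0\in X$. For $\nu=0$, (iii) is contained in Theorem
\ref{inviscid}. For $\nu>0$, Theorem \ref{viscous} gives a global weak
solution which is smooth for $t>0$, and its energy is non-increasing
by the energy identity. To obtain infinitely many, take any finite
number of distinct small data. Their mild solutions are global, decay,
and are still distinct at some time $\tau>0$. If we apply Theorem
\ref{viscous} to each of them with a sufficiently small $\eps<\tau$,
we get the same number of distinct solutions with datum $v_0$. So (ii)
implies (iii), and (iii) trivially implies (i).
\end{proof}

\begin{proof}[Proof of Corollary \ref{scales}]
Part (a) follows from (\ref{embed}), as finite measures belong to
$W^{-1,p}$ when $p'>d$. For (b), define the distributions
\[
\zeta(x_1)=\sum_{j\geq1}j^{-1/2}\cos(2^jx_1),\qquad
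v_0=\zeta'(x_1)\,e_2.
\]
The $j$th dyadic block of $v_0$ has supremum $2^jj^{-1/2}$, so
$v_0\in B^{-1}_{\infty,r}$ for all $r>2$. Suppose that $v_0=\PP\dv S$
with $S\in L^1$. Testing with fields $\beta(x_1)e_2$ shows that, up to
an additive constant, $\zeta$ is the average of $S_{21}$ over
$x_2,\dots,x_d$. Thus $\zeta\in L^1(\T)$, and its Fej\'er means are
bounded in $L^1$. For trigonometric polynomials with frequencies
$\pm2^j$, the $L^1$ and $L^2$ norms are equivalent
\cite[Chapter V]{zygmund}. Hence $\zeta\in L^2$, which contradicts
$\sum_jj^{-1}=\infty$. So no nonzero multiple of $v_0$ lies in $X$,
and Theorem \ref{main} applies.
\end{proof}

\begin{thebibliography}{99}

\bibitem{bp} J.~Bourgain and N.~Pavlovi\'c. Ill-posedness of the
Navier--Stokes equations in a critical space in 3D.
\emph{J. Funct. Anal.}, 255:2233--2247, 2008.

\bibitem{bv} T.~Buckmaster and V.~Vicol. Nonuniqueness of weak
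solutions to the Navier--Stokes equation.
\emph{Ann. of Math.}, 189:101--144, 2019.

\bibitem{cdp} A.~Cheskidov, M.~Dai and S.~Palasek. Instantaneous
Type I blow-up and non-uniqueness of smooth solutions of the
Navier--Stokes equations. arXiv:2511.09556, 2025.

\bibitem{ch} A.~Cheskidov and H.~Hou. Global existence of smooth
solutions to the Navier--Stokes equations for initial data with
infinite energy. arXiv:2610.18797, 2026.

\bibitem{cp} M.~P.~Coiculescu and S.~Palasek. Non-uniqueness of smooth
solutions of the Navier--Stokes equations from critical data.
arXiv:2503.14699, 2025.

\bibitem{dls} C.~De Lellis and L.~Sz\'ekelyhidi Jr. On admissibility
criteria for weak solutions of the Euler equations.
\emph{Arch. Ration. Mech. Anal.}, 195:225--260, 2010.

\bibitem{fjr} E.~B.~Fabes, B.~F.~Jones and N.~M.~Rivi\`ere. The initial
value problem for the Navier--Stokes equations with data in $L^p$.
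\emph{Arch. Ration. Mech. Anal.}, 45:222--240, 1972.

\bibitem{ghm} F.~Gancedo, A.~Hidalgo-Torn\'e and F.~Mengual.
Dissipative Euler flows originating from circular vortex filaments.
arXiv:2404.04250, 2024.

\bibitem{gm} Y.~Giga and T.~Miyakawa. Solutions in $L_r$ of the
Navier--Stokes initial value problem.
\emph{Arch. Ration. Mech. Anal.}, 89:267--281, 1985.

\bibitem{hopf} E.~Hopf. \"Uber die Anfangswertaufgabe f\"ur die
hydrodynamischen Grundgleichungen.
\emph{Math. Nachr.}, 4:213--231, 1951.

\bibitem{kt} H.~Koch and D.~Tataru. Well-posedness for the
Navier--Stokes equations. \emph{Adv. Math.}, 157:22--35, 2001.

\bibitem{leray} J.~Leray. Sur le mouvement d'un liquide visqueux
emplissant l'espace. \emph{Acta Math.}, 63:193--248, 1934.

\bibitem{mny} C.~Miao, Y.~Nie and W.~Ye. Non-uniqueness of smooth
solutions to the Navier--Stokes equations on torus $\T^2$.
arXiv:2602.19074, 2026.

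\bibitem{nps} A.~R.~Nahmod, N.~Pavlovi\'c and G.~Staffilani. Almost
sure existence of global weak solutions for supercritical
Navier--Stokes equations.
\emph{SIAM J. Math. Anal.}, 45:3431--3452, 2013.

\bibitem{nash} J.~Nash. $C^1$ isometric imbeddings.
\emph{Ann. of Math.}, 60:383--396, 1954.

\bibitem{widder} D.~V.~Widder. Positive temperatures on an infinite
rod. \emph{Trans. Amer. Math. Soc.}, 55:85--95, 1944.

\bibitem{wiedemann} E.~Wiedemann. Existence of weak solutions for the
incompressible Euler equations.
\emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 28:727--730,
2011.

\bibitem{zygmund} A.~Zygmund. \emph{Trigonometric Series}, Vol.~I.
Cambridge University Press, second edition, 1959.

\end{thebibliography}

\end{document}
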